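\documentclass[10pt]{amsart}
\usepackage[margin=3.5cm]{geometry}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\bF}{{\mathbb F}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\RGamma}{\mathrm{R}\Gamma}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Fil}{\mathrm{Fil}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
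\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Rees}{Rees}

\newtheorem{pr}{Proposition}[section]
\newtheorem{thm}[pr]{Theorem}
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[pr]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Degeneration for quasi-F-split log Fano varieties]{Hodge-to-de Rham degeneration over an arbitrary base for quasi-F-split log Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hodge-to-de Rham spectral sequence of a smooth proper family of quasi-$F$-split Fano varieties degenerates over every noetherian base, in particular over $\bZ/p^n$, with no restriction on the dimension. The same holds for log Fano pairs with simple normal crossings and for their strata, hence for smooth hypersurfaces of any degree in these varieties. The proof lifts the structure sheaf to a sheaf of associative algebras over the complex cobordism spectrum, and then uses the Frobenius of that spectrum.
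\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a perfect field of characteristic $p$, and put $W=W(k)$. For a smooth proper $W$-scheme of relative dimension less than $p$, the Hodge-to-de Rham spectral sequence degenerates modulo $p$ by Deligne-Illusie \cite{DI}. It even degenerates modulo every power of $p$, see \cite{FM} and \cite[Theorem 8.2.6]{Ogus}, so that Hodge and de Rham cohomology have the same torsion. In larger dimensions this can fail already modulo $p$ \cite{Pet1}.

Petrov \cite{Pet2} removed the bound on the dimension from the mod $p$ statement for quasi-$F$-split varieties, that is, those for which $\cO_X\to F_*W_n(\cO_X)/p$ splits for some $n$. His argument lives in characteristic $p$ and says nothing modulo $p^2$. He raises the question of degeneration over $\bZ/p^n$ and over general rings in \cite[Remark 5.2(3)]{Pet2}, in the setting of classifying stacks. In this paper we obtain degeneration over all noetherian bases, in all dimensions, for quasi-$F$-split varieties of Fano type.

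We call a projective simple normal crossings (snc) pair $(X,D=\sum D_i)$ over a field {\it log Fano} if $-(K_X+\sum\delta_iD_i)$ is ample for some rational numbers $0\leq\delta_i<1$.

\begin{thm}\label{intro: main}
Let $X\to S$ be a smooth proper morphism to a noetherian scheme, and let $D=D_1+\ldots+D_r$ be a relative snc divisor. Assume that for every geometric point $s$ of positive characteristic, $X_s$ is quasi-$F$-split and $(X_s,D_s)$ is log Fano. Let $f:Y\to S$ be either $X$ or an intersection of some of the $D_i$, and let $E$ be the restriction to $Y$ of a sum, possibly empty, of some of the remaining $D_i$. Then the spectral sequence
\[
E_1^{i,j}=R^jf_*\Omega^i_{Y/S}(\log E)\Rightarrow R^{i+j}f_*\Omega^{\bullet}_{Y/S}(\log E)
\]
degenerates at the first page, and does so after every base change $S'\to S$.
\end{thm}

The coefficients $\delta_i$ may be zero. So if the fibers of $X$ are Fano, then $D$ is arbitrary, and $Y$ can be Calabi-Yau or of general type. Over $W$ we get:

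\begin{cor}\label{intro: crystalline}
Let $X$ be a smooth proper $W$-scheme whose special fiber is a quasi-$F$-split Fano variety. Let $Y$ be $X$ or a divisor in $X$ that is smooth over $W$. Then for every $n$ there is an isomorphism of $W$-modules
\[
H^n_{\mathrm{cris}}(Y_k/W)\simeq\bigoplus_{i+j=n}H^j(Y,\Omega^i_{Y/W}).
\]
\end{cor}

Over a perfect field the degeneration for $(X,D)$ is due to Petrov when $D=0$, and to Ishizuka-Yoshikawa \cite{IY} in general. Degeneration over $W/p^n$ follows formally from degeneration over $k$ when de Rham cohomology is torsion-free, so our results are about torsion. In Theorem \ref{intro: main} it can have any exponent: for a smooth hypersurface $E\subset\bP^d_W$ of degree $p^a$ with $d\geq 3$, the second logarithmic de Rham cohomology group is $W/p^a$.

Theorem \ref{intro: main} comes from two results that do not mention Frobenius splittings. Put $A=W[[z_1,\ldots,z_l]]$ and let $\MU$ be the complex cobordism spectrum. A smooth toric scheme $P_A$ has a tautological model over $\MU$. An {\it $\MU$-lift} of a closed subscheme $Y\subset P_A$ is a lift of $\cO_Y$ to a sheaf of associative algebras on this model (Definition \ref{lift: def}).

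\begin{thm}[Propositions \ref{lift: criterion}, \ref{lift: embedding}]\label{intro: lift}
Let $X$ be a smooth projective $A$-scheme with a relative snc divisor $D$. Assume that the closed fiber satisfies
\begin{equation}\label{intro: vanishing}
H^b\bigl(X_k,\textstyle\bigwedge^aT_{X_k}(-\log D_k)\bigr)=0\quad\text{for all }b>a\geq 0.
\end{equation}
Then there is a closed embedding of $X$ into a smooth toric scheme $P_A$ for which the $D_i$ are cut out by toric divisors and $X$ has an $\MU$-lift.
\end{thm}

\begin{thm}\label{intro: splitting}
Let $Y\subset P_A$ be a closed subscheme, smooth and proper over $A$, that has an $\MU$-lift. Let $E$ be a relative snc divisor on $Y$ whose components are cut out by toric divisors. Then $\RGamma(Y,\Omega^{\bullet}_{Y/A}(\log E))$ with its Hodge filtration is isomorphic to the base change of a split filtered complex of $W$-modules.
\end{thm}

Quasi-$F$-split log Fano pairs satisfy (\ref{intro: vanishing}) by the decomposition theorem of \cite{Pet2} and \cite{IY}. This is the only place where the splitting is used.

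Theorem \ref{intro: lift} rests on the fact that the Hochschild cohomology sheaves of $X$ relative to $P$ are the symmetric powers of the normal bundle, placed in even degrees. For Theorem \ref{intro: splitting} we deform the de Rham complex over the ring $\MU_*$, and show that Hodge and de Rham cohomology are two specializations of one complex. To first order, the Frobenius of $\MU$ acts on the coefficients $v_0=p,v_1,v_2,\ldots$ of the $p$-series by the {\it invertible} substitution $v_j\mapsto v_0+\ldots+v_j$. This makes the pages of a Bockstein-type spectral sequence into Fontaine-Laffaille modules, of unrestricted weights, and forces their rank to be the same at the two specializations.

The use of spectral lifts and of the cyclotomic Frobenius to prove degeneration goes back to Kaledin \cite{Kal} and Mathew \cite{Mat}, who work with lifts over the sphere. Devalapurkar \cite{Dev} treats lifts over truncated Brown-Peterson spectra, with a bound on the dimension. These results concern degeneration over a field. The local version of Theorem \ref{intro: lift} is close to Angeltveit's theorem \cite{Ang} on regular quotients of even ring spectra. Our complex over $\MU_*$ is built by descent to even spectra, following \cite{BMS}, \cite{LW}, \cite{HRW}; Wagner \cite{Wag} uses associative lifts in a similar way over $ku$.

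We do not prove degeneration modulo $p^n$ for all quasi-$F$-split varieties. In particular, (\ref{intro: vanishing}) fails for varieties with trivial canonical bundle, and our method reaches them only when they are strata as above. For general quasi-$F$-split Calabi-Yau varieties, degeneration modulo $p^n$ is what limits the dimension in Takamatsu's lifting theorem \cite{Tak}, and we leave that problem open.

Section \ref{prelim} contains the vanishing (\ref{intro: vanishing}), the linear algebra of Fontaine-Laffaille modules, and the computation of the Frobenius of $\MU$. In Section \ref{lift} we prove Theorem \ref{intro: lift}. Section \ref{complex} constructs the complex over $\MU_*$, and Section \ref{splitting} proves a splitting theorem for such complexes. Section \ref{base} finishes the proofs of the remaining statements.

\section{Preliminaries}\label{prelim}

Throughout, $p$ is any prime and $\sigma$ is the Frobenius of $k$ or of $W$. Modules are graded by {\it weight}, and $t$ is a variable of weight $-1$.

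\subsection{Filtered complexes.} For a complex $C$ with a decreasing filtration we put $\Rees(C)=\bigoplus_w\Fil^wC$, where $t$ acts by the maps $\Fil^{w+1}\to\Fil^w$. Thus $\Rees(C)/t=\gr C$ and $\Rees(C)/(t-1)=C$. We call $C$ {\it split} if $\Rees(C)\simeq(\gr C)[t]$ in the graded derived category. This property is preserved by derived base change and by duality, and it implies that the spectral sequence of $C$ degenerates at the first page.

\begin{lm}\label{prelim: split criterion}
Let $K$ be a bounded complex of finite free graded $W[t]$-modules. If $H^n(K/t)\simeq H^n(K/(t-1))$ as $W$-modules for all $n$, then $K\simeq (K/t)[t]$.
\end{lm}

\begin{proof}
Put $Q=\Hom_{W[t]}((K/t)[t],K)$. Complexes over $W$ are determined by their cohomology, so $Q/t\simeq Q/(t-1)$. Fix $m$ and let $N=H^*(Q/p^m)$. Denote by $\ell$ the total length, and by $N[t]$ the kernel of $t$ on $N$. Since $t-1$ is injective on $N$, the equivalence above gives
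\[
\ell(N/t)+\ell(N[t])=\ell(N/(t-1)).
\]
On the other hand, $\ell(N/t)-\ell(N[t])$ and $\ell(N/(t-1))$ both equal $\ell(N_w)$ for $w\ll0$. Hence $N[t]=0$.

The obstruction to lifting $\mathrm{id}\in H^0(Q/t)$ is a class in $H^1(Q)$ of weight $1$ that is killed by $t$. It dies in every $H^1(Q/p^m)$, so it is zero. A lift of the identity is the required equivalence.
\end{proof}

\subsection{Vanishing for log Fano pairs.} We use the following form of Petrov's theorem \cite[Theorem 1.1]{Pet2}, due to Ishizuka-Yoshikawa \cite[Theorems A and B(1)]{IY}. If $X$ is a smooth quasi-$F$-split variety over $k$ and $D$ is any snc divisor, then $F_*\Omega^{\bullet}_X(\log D)\simeq\bigoplus_i\Omega^i_X(\log D)[-i]$ in the derived category of $\cO_X$-modules. The next lemma is then an argument of Hara \cite[\S3]{Hara}.

\begin{lm}\label{prelim: vanishing}
A log Fano pair $(X,D)$ over $k$ with $X$ quasi-$F$-split satisfies (\ref{intro: vanishing}).
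\end{lm}

\begin{proof}
Let $d=\dim X$ and fix $n<d$. For an ample $\bQ$-divisor $H$ with fractional part supported on $D$, put $h(H)=\sum_{a+j=n}\dim H^j(X,\Omega^a_X(\log D)(\lfloor -H\rfloor))$. The decomposition and the projection formula give
\[
h(H)=\dim H^n\bigl(X,\Omega^{\bullet}_X(\log D)(p\lfloor -H\rfloor)\bigr).
\]
We have $0\leq\lfloor -pH\rfloor-p\lfloor -H\rfloor\leq (p-1)D$. By \cite[Lemma 3.3]{Hara} the last complex is therefore quasi-isomorphic to $\Omega^{\bullet}_X(\log D)(\lfloor -pH\rfloor)$, and $h(H)\leq h(pH)$. Serre vanishing and duality give $h(p^eH)=0$ for large $e$, so $h(H)=0$.

Taking $H=-K_X-\sum\delta_iD_i$ we get $H^j(X,\Omega^a_X(\log D)\otimes\omega_X)=0$ for $a+j<d$. This is Serre dual to (\ref{intro: vanishing}).
\end{proof}

\subsection{Fontaine-Laffaille modules.} A {\it finite FL-module} is a finite-dimensional $k$-vector space $V$ with a finite decreasing filtration and a $\sigma$-linear bijection $\varphi:\gr V\to V$, cf. \cite{FL}. We impose no bound on the weights. An {\it FL-module} is a filtered vector space with a map $\varphi:\gr V\to V$ that is a directed union of finite FL-submodules.

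A morphism $u$ of finite FL-modules has the same rank as $\gr u$, so it is strict. Consequently all morphisms of FL-modules are strict, and their kernels, images and cokernels are FL-modules. So are tensor products, and duals of finite FL-modules.

We regard a graded space as filtered by $\Fil^w=\bigoplus_{w'\geq w}$. Let $k[v]=k[v_0,v_1,\ldots]$, where $v_j$ has weight $p^j-1$. The word {\it degree} will refer to the polynomial degree. Let $g$ be the $\sigma$-linear ring automorphism
\begin{equation}\label{prelim: g}
g(v_j)=v_0+v_1+\ldots+v_j.
\end{equation}
It preserves the finite-dimensional spaces of polynomials of given degree and bounded weight. So $\varphi=g$ makes $k[v]$ an algebra in FL-modules.

\begin{lm}\label{prelim: simple}
Every non-zero finite FL-submodule $I$ of the degree $s$ part of $k[v]$ contains $v_0^s$.
\end{lm}

\begin{proof}
Write $g=g_0\sigma$, where $\sigma$ acts on coefficients and $g_0$ is $k$-linear. The operator $g_0-1$ strictly lowers weights. Let $Z=\gr I$ be the span of the lowest weight terms of elements of $I$. Since $I=g(Z)$, the span of their highest weight terms is $\sigma(Z)$, which has the same weights as $Z$. So the lowest and highest weights of a generator of $\det I$ agree, and $I$ is a graded subspace. Thus $I=Z=\sigma(Z)$ and $g_0(I)=I$.

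Let $u\in I$ be a non-zero homogeneous element of minimal weight. Then $g_0u=u$. View $u$ as a function of the additive series $v(x)=\sum v_jx^{p^j}$ over $\overline{k}$. The inverse of the substitution (\ref{prelim: g}) is $v(x)\mapsto v(x-x^p)$. By homogeneity, $u$ is invariant under $v(x)\mapsto v(x-cx^p)$ for all $c\in\overline{k}$. Every additive polynomial over $\overline{k}$ with linear term $x$ is a composite of polynomials $x-cx^p$, as one sees by choosing a flag in its group of roots. Hence $u(v(x))=u(v_0x)$ whenever $v_0\neq0$, and $u$ is a multiple of $v_0^s$.
\end{proof}

\begin{lm}\label{prelim: projective}
Let $V$ be a module over $k[v]$ in FL-modules, graded by degree and finitely presented over $k[v]$. Then $(\gr V)[1/v_0]$ is a finite projective $k[v][1/v_0]$-module.
\end{lm}

\begin{proof}
Choose a homogeneous presentation $P_1\otimes k[v]\to P_0\otimes k[v]\to V\to0$ in FL-modules, with $P_0$ and $P_1$ finite. The ideal of $j\times j$ minors is the image of a morphism of FL-modules $(P_1\otimes P_0^{\vee})^{\otimes j}\otimes k[v]\to k[v]$. By Lemma \ref{prelim: simple} it is zero or contains a power of $v_0$. So every Fitting ideal of $V[1/v_0]$ is zero or the unit ideal, and $V[1/v_0]$ is projective. Finally, $\varphi:\gr V\to V$ is a $g$-semilinear bijection and $g(v_0)=v_0$.
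\end{proof}

\subsection{Frobenius of complex cobordism.}\label{prelim: MU} Let $\bT$ be the circle group, and let $G$ be the universal formal group law over $\MU_*$. We place $\pi_{2w}$ in weight $w$. Power series rings are understood in the graded sense, so that $\pi_*\MU^{h\bT}=\MU_*[[t]]$ and $\pi_*\MU^{t\bT}=\MU_*((t))$ for the trivial action. Working $p$-adically, put
\[
f(x)=x\prod_{i=1}^{p-1}\frac{x+_G[i](t)}{[i](t)}.
\]

\begin{pr}[Carmeli-Luecke \cite{CL}]\label{prelim: lift of frobenius}
The Tate-valued Frobenius $\MU\to\MU^{tC_p}$ lifts to an $\mathbb{E}_{\infty}$-map $\MU\to(\MU^{\wedge}_p)^{t\bT}$. On homotopy groups this map classifies the formal group law $G'(x,y)=f(G(f^{-1}(x),f^{-1}(y)))$.
\end{pr}

We recall the construction. Let $L$ be the standard character of $\bT$ and put $\rho=1\oplus L\oplus\ldots\oplus L^{p-1}$. For a complex vector space $V$, compose the inclusion $S^V\to S^{V\otimes\rho}$ with the structure map to periodic cobordism. The composite is $\bT$-invariant and lax symmetric monoidal in $V$. It inverts the Bott class in the Tate construction, and its rank zero part is the required map. The Euler class of a line bundle tensored with $\rho$ gives the formula for $f$. Since $\rho$ restricts to the regular representation of $C_p$, the inclusion restricts to the diagonal $S^V\to(S^V)^{\wedge p}$, which induces the Tate diagonal.

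Let $\bS_A=\bS_W[[z_1,\ldots,z_l]]$, where $\bS_W$ is the ring of spherical Witt vectors. Put
\[
B=\MU\otimes\bS_A,\qquad \Lambda=\pi_*B=\MU_*\otimes A,\qquad \fm=\ker(\Lambda\to k).
\]
For a commutative monoid $M$, the Tate-valued Frobenius of $\bS_A[M]$ is induced by the endomorphism given by $\sigma$, $z_i\mapsto z_i^p$ and $m\mapsto m^p$, cf. \cite[Construction 11.5]{BMS}, \cite{KN}. Together with Proposition \ref{prelim: lift of frobenius} and the universal property of $\THH$, this makes $\THH(B[M])\to B[M]$ a map of $p$-cyclotomic $\mathbb{E}_{\infty}$-rings, naturally in $M$. Here $\bT$ acts trivially on the target.

For a connective $\mathbb{E}_1$-algebra $\cA$ over $B[M]$, the spectrum $T=\THH(\cA/B[M])^{\wedge}_p$ is therefore $p$-cyclotomic. By \cite[Lemma II.4.2]{NS} we get a map
\begin{equation}\label{prelim: phi}
\varphi:\pi_*T^{h\bT}\to\pi_*T^{t\bT}=(\pi_*T^{h\bT})[1/t],
\end{equation}
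natural in $(M,\cA)$. For $M$ trivial and $\cA=B$ it is a graded ring homomorphism, which we denote by
\[
\Phi:\Lambda[[t]]\to\Lambda((t)).
\]
In general $\varphi$ is semilinear with respect to $\Phi$ and $m\mapsto m^p$, and it is multiplicative if $\cA$ is an $\mathbb{E}_{\infty}$-algebra.

We need $\Phi$ to first order. By Lazard's theorem, $\MU_*=\bZ[a_1,a_2,\ldots]$ with
\[
G(x,y)\equiv x+y+\sum_n\frac{a_n}{\nu_n}\bigl((x+y)^{n+1}-x^{n+1}-y^{n+1}\bigr)
\]
modulo decomposables. Here $\nu_n=q$ if $n+1$ is a power of a prime $q$, and $\nu_n=1$ otherwise. Let $v_j$ be the coefficient of $x^{p^j}$ in $[p](x)$. Modulo $\fm^2$ we have $[p](x)\equiv\sum v_jx^{p^j}$, and for $j\geq1$ the element $v_j$ is a unit multiple of $a_{p^j-1}$. Hence
\[
\gr_{\fm}\Lambda=k[v]\otimes k[y],
\]
where the variables $y$ are the $z_i$ and those $a_n$ for which $n+1$ is not a power of $p$. We write $\fm^s[[t]]$ and $\fm^s((t))$ for the series with all coefficients in $\fm^s$.

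\begin{lm}\label{prelim: first order}
\begin{enumerate}
\item $\Phi(t)$ is a unit multiple of $[p](t)$, and $\Phi(\fm^s[[t]])\subset\fm^s((t))$.
\item The map induced by $\Phi$ on associated graded rings kills $t$. After setting $t=1$ in the target, it is a ring map $g$ from $k[v]\otimes k[y]$ to its completion with respect to weight. On $k[v]$ it is given by (\ref{prelim: g}).
\item Modulo the $v_j$, the image under $g$ of a variable $y$ is a linear combination of variables $y$ of strictly larger weight.
\end{enumerate}
\end{lm}

\begin{proof}
For any $\MU$-module $N$ with a $\bT$-action we have $N^{h\bT}/t=N$. Taking $N=B^{tC_p}$ shows that $\Phi(t)$ generates the kernel of $\Lambda((t))\to\pi_*B^{tC_p}=\Lambda((t))/[p](t)$. In particular $\Phi(t)\in\fm((t))$. Modulo $\fm$ the series $f(x)\equiv x-t^{1-p}x^p$ is additive, so $G'$ is the additive law, and $\Phi(\fm)\subset\fm((t))$. Since $\fm^s[[t]]\subset\fm^s\Lambda[[t]]+t^s\Lambda[[t]]$, this proves (1) and the first claim of (2).

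Modulo $\fm^2$, the identity $[p]_{G'}(f(x))=f([p]_G(x))$ reads
\[
\sum_j g(v_j)\bigl(x^{p^j}-x^{p^{j+1}}\bigr)=\sum_j v_jx^{p^j}.
\]
This is (\ref{prelim: g}).

For (3), note that $g(z_i)=0$. To treat the $a_n$, work modulo $\fm^2$ and all $v_j$. Then $e(x)=x+\sum b_nx^{n+1}$ is an isomorphism from the additive law to $G$, where $b_n=a_n/\nu_n$ and $n+1$ is not a power of $p$. Put $\tau=e^{-1}(t)$ and $h(x)=x^p-\tau^{p-1}x$. For a unit $c$ we have
\[
f(e(x))=c\prod_{i\in\bF_p}e(x+i\tau)=c\,h(x)\Bigl(1+\sum_nb_n\sum_{i\in\bF_p}(x+i\tau)^n\Bigr).
\]
The inner sum is invariant under $x\mapsto x+\tau$. So it equals $P_n(h(x))$ for a polynomial $P_n$ of degree at most $n/p$. Since $h$ is an automorphism of the additive law, $G'$ is the conjugate of that law by $cx(1+\sum b_nP_n(x))$. Thus for $m\geq 1$, the coefficients of $G'$ in total degree $m+1$ involve only the $b_n$ with $n\geq pm$.
\end{proof}

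\section{Lifting over complex cobordism}\label{lift}

Let $P$ be a smooth toric scheme over $\bZ$. It is covered by finitely many toric affine charts. We write their intersections as $\Spec\bZ[M_I]$, with $M_I\simeq\bN^a\times\bZ^b$. Let $P_B$ be the spectral scheme glued from the rings $B[M_I]$. Its base change along $B\to\pi_0B=A$ is $P_A$.

\begin{definition}\label{lift: def}
An {\it $\MU$-lift} of a closed subscheme $Y\subset P_A$ is a connective quasi-coherent sheaf $\cA$ of $\mathbb{E}_1$-algebras on $P_B$, with an equivalence $\cA\otimes_BA\simeq\cO_Y$ of $\mathbb{E}_1$-algebras on $P_A$.
\end{definition}

A toric prime divisor $P_i\subset P$ is given on each chart by a surjection of pointed monoids. So $\cO_{P_i}$ lifts to an $\mathbb{E}_{\infty}$-algebra on $P_B$. Suppose that the schemes $E_i=Y\cap P_i$ form a relative snc divisor on a smooth $Y$. Tensoring $\cA$ with these algebras gives $\MU$-lifts of all the intersections $E_J=\bigcap_{i\in J}E_i$, compatible with the inclusions between them.

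\begin{pr}\label{lift: criterion}
Let $Y\subset P_A$ be a closed subscheme, smooth over $A$, with normal bundle $N$. If $H^i(Y,\Sym^jN)=0$ for all odd $i$ and all $j\geq1$, then $Y$ has an $\MU$-lift.
\end{pr}

\begin{proof}
It is enough to construct compatible lifts $\cA_m$ over the truncations $B_m=\tau_{\leq2m}B$, starting from $\cA_0=\cO_Y$. Let $\Lambda_m=\pi_{2m}B$, a finite free $A$-module. Then
\[
B_m=B_{m-1}\times_{A\oplus\Lambda_m[2m+1]}A.
\]
Connective modules, and hence connective algebras, can be glued along this square \cite[Theorem 16.2.0.2]{SAG}. So $\cA_{m-1}$ lifts provided that its base change $\cA'$ to $A\oplus\Lambda_m[2m+1]$ is the trivial deformation of $\cO_Y$. For this it suffices that $\cA'\to\cO_Y$ have a section as a map of algebras on $P_A$.

This map is a square-zero extension by $\cO_Y\otimes_A\Lambda_m[2m+1]$. By \cite[\S7.4.1]{HA} it is classified by an element of $\Ext^{2m+2}(\mathcal{L},\cO_Y)\otimes_A\Lambda_m$. Here $\mathcal{L}$ is the fiber of the multiplication $\cO_Y\otimes^L_{\cO_{P_A}}\cO_Y\to\cO_Y$, and $\Ext$ is taken in bimodules.

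The Hochschild homology $\HH(\cO_Y/\cO_{P_A})$ has homotopy sheaves $\Gamma^j(N^{\vee})$ in degrees $2j$. Dually, Hochschild cohomology has cohomology sheaves $\Sym^jN$ in degrees $2j$. Thus $R\mathcal{H}om(\mathcal{L},\cO_Y)$ has cohomology sheaves $\Sym^jN$ in degrees $2j-1$, for $j\geq1$. The group $\Ext^{2m+2}(\mathcal{L},\cO_Y)$ is built from subquotients of the groups $H^{2m+3-2j}(Y,\Sym^jN)$, so it vanishes.
\end{proof}

\begin{pr}\label{lift: embedding}
Let $(X,D)$ be as in Theorem \ref{intro: lift}. There is a closed embedding $X\subset P_A$ such that the $D_i$ are cut out by toric divisors and $H^i(X,\Sym^jN)=0$ for all $i>0$ and $j\geq0$.
\end{pr}

\begin{proof}
Choose an ample line bundle $H$ such that all $H(D_i)$ are ample. Put $L_0=H^{m}$ and $L_i=L_0(D_i)$ for $1\leq i\leq r$. A non-empty tensor product $L$ of these bundles is the product of $H^{m-1}$ with a nef bundle. Take $m$ so large that all $L_i$ are very ample and that, by Fujita's vanishing theorem \cite{Fuj},
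\begin{equation}\label{lift: fujita}
H^{b}\bigl(X_k,\textstyle\bigwedge^aT_{X_k}(-\log D_k)\otimes L\bigr)=0
\end{equation}
for all such $L$, all $a$, and all $b>0$.

The $L_i$ embed $X$ into $\bP^{n_0}\times\ldots\times\bP^{n_r}$. Let $e_i$ be the hyperplane classes, and let $P$ be the total space of $\bigoplus_{i=1}^r\cO(e_i-e_0)$ over this product. The equations of the $D_i$ lift the embedding to $X\subset P_A$. Then $D_i=X\cap P_i$, where $P_i$ is the zero locus of the $i$-th fiber coordinate.

Put $\cW=\bigoplus_{i=0}^r\cO(e_i)^{n_i+1}$. The Euler sequence presents $T_P(-\log\sum P_i)$ as the cokernel of an injection $\cO^{r+1}\to\cW\oplus\cO^r$ whose second component is surjective. Hence $T_P(-\log\sum P_i)=\cW/\cO$. Since $X$ is transverse to all intersections of the $P_i$, we get exact sequences
\[
0\to\cT\to\cW|_X\to N\to0,\qquad 0\to\cO_X\to\cT\to T_X(-\log D)\to0.
\]
The Koszul resolution of $\Sym^jN$ has the term $\bigwedge^a\cT\otimes\Sym^{j-a}\cW$ in homological degree $a$. On $X_k$ this term has no cohomology in degrees greater than $a$, by (\ref{lift: fujita}) if $a<j$ and by (\ref{intro: vanishing}) if $a=j$. So $\Sym^jN$ has no higher cohomology on $X_k$, and hence none on $X$.
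\end{proof}

\section{De Rham cohomology over complex cobordism}\label{complex}

Let $K$ be a bounded complex of finite free graded $\Lambda[[t]]$-modules. Let $\varphi:K\to K[1/t]$ be a $\Phi$-semilinear map of complexes that preserves weights. By Lemma \ref{prelim: first order}(1), reducing the target modulo $\fm$ and setting $t=1$ gives a $\sigma$-linear map
\[
\overline{\varphi}:(K\otimes_{\Lambda[[t]]}k[t])/t\to(K\otimes_{\Lambda[[t]]}k[t])/(t-1).
\]

\begin{definition}
The pair $(K,\varphi)$ is a {\it $\varphi$-complex} if $\overline{\varphi}$ is a quasi-isomorphism.
\end{definition}

\begin{pr}\label{complex: construction}
For $(Y,E)$ as in Theorem \ref{intro: splitting} there is a $\varphi$-complex $K$ with
\[
K\otimes_{\Lambda[[t]]}A[t]\simeq\Rees\RGamma\bigl(Y,\Omega^{\bullet}_{Y/A}(\log E)(-E)\bigr).
\]
\end{pr}

\begin{proof}
All forms of Hochschild homology are $p$-completed in this proof. We assume that $E=0$ until the last step.

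{\it Step 1: construction.} Let $\cA_I$ and $R_I$ be the sections of the lift $\cA$ and of $\cO_Y$ over the chart with monoid $M_I$. Using the multiplication $M_I^{n+1}\to M_I$, put
\[
T^n_I=\THH(\cA_I/B[M_I^{n+1}]).
\]
This is functorial in $I$ and cosimplicial in $n$. We have $T^n_I\otimes_BA=\HH(R_I/A[M_I^{n+1}])$. Its homotopy groups are the $p$-completions of $\Gamma^j(J/J^2)$ in degrees $2j$, where $J=\ker(A[M_I^{n+1}]\to R_I)$, and they are flat over $A$.

The spectral sequence coming from the Postnikov filtration of $\MU$ is thus concentrated in even degrees. It shows that $\pi_*T^n_I$ is even and has a filtration, finite in each weight, with associated graded $\MU_*\otimes\pi_*\HH(R_I/A[M_I^{n+1}])$. Consequently, for $C=A$ or $C=k$,
\begin{equation}\label{complex: base change}
\pi_*T^n_I\otimes^L_{\Lambda}C\simeq\pi_*\HH(R_I\otimes_AC/C[M_I^{n+1}]).
\end{equation}
In each weight this tensor product is computed by a finite Koszul complex, so it commutes with the totalizations below. By evenness, $\pi_*(T^n_I)^{h\bT}$ is $t$-complete and $t$-torsion-free, and its quotient by $t$ is $\pi_*T^n_I$.

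Let $\cK$ be the total complex of the graded modules $\pi_*(T^n_I)^{h\bT}$, with the cosimplicial differential in $n$ and the alternating \v{C}ech differential in $I$. The maps (\ref{prelim: phi}) give $\varphi:\cK\to\cK[1/t]$.

{\it Step 2: comparison with de Rham cohomology.} Let $\cR_C$ be the complex built in the same way from the modules $\pi_*\HC^-(R_I\otimes_AC/C[M_I^{n+1}])$. It receives a map from $\cK$.

By \cite[Theorem 1.1]{Ant}, negative cyclic homology has a natural complete multiplicative filtration. Its $w$-th graded piece is the $w$-th step of the Hodge filtration on Hodge-completed derived de Rham cohomology, shifted by $2w$. In our case this piece lies in the single degree $2w$. So $\pi_{2w}\HC^-$ is the $w$-th step of the divided power filtration on the completed divided power envelope of $J$, and $t$ acts by the inclusions. For fixed $I$ we obtain the filtered \v{C}ech-Alexander complex of $R_I\otimes_AC$. The filtered Poincar\'e lemma \cite[Theorem 7.2]{BO} gives
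\[
\cR_C\simeq\Rees\RGamma(Y_C,\Omega^{\bullet}_{Y_C/C}).
\]

By (\ref{complex: base change}), the complex $(\cK/t)\otimes^L_{\Lambda}A\simeq\cR_A/t$ is perfect over $A$. Now $\cK$ is $t$-complete, and $\cK/t$ lives in non-negative weights. By the graded and the $t$-adic Nakayama lemmas we can lift the generators of a finite free model of $\cR_A/t$ to $\cK$, starting from the top degree. This produces a quasi-isomorphism $K\to\cK$ from a bounded complex of finite free graded $\Lambda[[t]]$-modules. The map $K\otimes_{\Lambda[[t]]}C[t]\to\cR_C$ is a quasi-isomorphism modulo $t$ by (\ref{complex: base change}). It is then a quasi-isomorphism, because both sides are $t$-complete. Since $K$ is free, $\varphi$ transfers up to homotopy to a map $K\to K[1/t]$.

{\it Step 3: the Cartier isomorphism.} The kernel of the surjection $\cK\to\cR_k/t$ is $(\fm,t)\cK$. So $\varphi$ induces a map $\cR_k/t\to\cR_k/(t-1)$, and this map represents $\overline{\varphi}$. It is defined chart by chart. On the chart $I$ it induces maps
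\[
\Omega^w_{R/k}\to H^w_{\dR}(R/k),\qquad R=R_I\otimes_Ak.
\]
We claim that they are non-zero constant multiples of the inverse Cartier isomorphisms. This will show that $\overline{\varphi}$ is a quasi-isomorphism.

The construction is natural for the unit map $B[M_I]\to\cA_I$, and $\Omega^w_{k[M_I]/k}\to\Omega^w_{R/k}$ is surjective. So we may assume that $\cA_I=B[M_I]$. Then $\varphi$ is multiplicative, and in weight $0$ it induces the $p$-th power map on $k[M_I]$. It remains to find the image of $dx$ for a coordinate $x\in M_I$.

Let $x_0,x_1\in\pi_0(T^1_I)^{h\bT}$ be the two copies of $x$. Their difference vanishes in $\pi_0T^1_I$, so $x_0-x_1=t\epsilon$ for a unique $\epsilon$ of weight $1$. This element is a cocycle, and it represents $dx$ up to a universal sign. Applying $\varphi$ we get
\[
\Phi(t)\varphi(\epsilon)=x_0^p-x_1^p.
\]
By Lemma \ref{prelim: first order}(1), $\Phi(t)$ maps to $cpt$ in $A[t^{\pm1}]$, with $c\in A^{\times}$. The terms of $\cR_A$ are $p$-torsion-free. So the image of $\varphi(\epsilon)$ in $\cR_A/(t-1)$ is $c^{-1}(x_0^p-x_1^p)/p$. The differential of $(x_0^p-x_1^p)/p$ is $x_0^{p-1}dx_0-x_1^{p-1}dx_1$, so this cocycle represents $x^{p-1}dx$ up to the same sign. The claim follows.

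{\it Step 4: the boundary.} For general $E$, apply Steps 1--3 to the $\MU$-lifts of the intersections $E_J$. This gives a commutative cube of complexes $\cK$ with Frobenius maps. Take a finite free model of its total complex, and use the exact sequences
\[
0\to\Omega^w_{Y}(\log E)(-E)\to\Omega^w_Y\to\bigoplus_i\Omega^w_{E_i}\to\bigoplus_{i<j}\Omega^w_{E_i\cap E_j}\to\ldots\qedhere
\]
\end{proof}

\section{Splitting of \texorpdfstring{$\varphi$}{phi}-complexes}\label{splitting}

This section is pure algebra. Its main result is the following.

\begin{thm}\label{splitting: main}
For every $\varphi$-complex $K$ there is a perfect complex $H$ of graded $W$-modules such that $K\otimes_{\Lambda[[t]]}A[t]\simeq H\otimes_WA[t]$.
\end{thm}

We abbreviate $\fm^s[[t]]K$ to $\fm^sK$. After discarding a contractible summand we may assume that the differential of $K$ vanishes modulo $(\fm,t)$. Then $\overline{\varphi}$ is a quasi-isomorphism from a complex with zero differential to a complex of the same total dimension. So the differential of $K$ vanishes modulo $\fm$, and $\overline{\varphi}$ is bijective. In other words, $K/\fm K$ is the Rees module of a finite FL-module $\overline{K}$. The weight $0$ part of $\Lambda((t))$ is a local ring with residue field $k$, so the linearization
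\begin{equation}\label{splitting: linearization}
\Phi^*K\to K[1/t]
\end{equation}
of $\varphi$ is an isomorphism of complexes.

Consider the spectral sequence of the filtration $\fm^sK$, indexed so that $d_r$ raises $s$ by $r$. Its first page is $E_1(K)=\gr_{\fm}K$. By Lemma \ref{prelim: first order}, the map $\varphi$ induces $g$-semilinear maps
\[
\varphi:E_r(K)/t\to E_r(K)/(t-1)
\]
that commute with $d_r$.

The filtered spaces $V=\bigoplus_sV^s$ below are graded by degree. Each $\gr V^s$ has weights bounded below and is finite-dimensional in each weight. We write $\widehat{V}$ for the degreewise completion with respect to the filtration, and put $R(V)=\Rees(\widehat{V})$. Thus $R(V)/t=\gr V$ and $R(V)/(t-1)=\widehat{V}$. The functor $R$ commutes with taking cohomology of complexes whose differentials are strict.

\begin{pr}\label{splitting: pages}
For each $r\geq1$ there is a bounded complex $V_r$ of finitely presented $k[v]$-modules in FL-modules such that
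\[
E_r(K)\simeq R(V_r\otimes k[y])
\]
as complexes of modules over $\gr_{\fm}\Lambda[[t]]$, and $\varphi$ restricts on $\gr V_r$ to the structure map of $V_r$. Moreover, $V_{r+1}=H^*(V_r)$.
\end{pr}

\begin{proof}
We have $E_1(K)=R(V_1\otimes k[y])$ with $V_1=\overline{K}\otimes k[v]$. Suppose that we have found $V=V_r$ and the isomorphism, apart from the statement about differentials. We will show that $d_r$ is induced by an endomorphism of the FL-module $V$.

Let $d$ and $\overline{d}$ be the reductions of $d_r$ modulo $t-1$ and modulo $t$. So $d$ is a filtered endomorphism of the completion of $V\otimes k[y]$, and $\overline{d}=\gr d$. Fix $s$, and expand both maps in the monomials $\mu$ of $k[y]$:
\[
d(u)=\sum_{\mu}d_{\mu}(u)\mu\quad(u\in\widehat{V}^s),\qquad\overline{d}(u)=\sum_{\mu}\overline{d}_{\mu}(u)\mu\quad(u\in\gr V^s).
\]
Only monomials of degree at most $s+r$ occur, the second sum is finite, and $d_{\mu}=0$ implies $\overline{d}_{\mu}=0$. Compatibility with $\varphi$ says that
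\begin{equation}\label{splitting: commutation}
d(\varphi(u))=\sum_{\nu}\varphi(\overline{d}_{\nu}(u))\,g(\nu)\qquad(u\in\gr V^s).
\end{equation}

Suppose that $d_{\mu}\neq0$ for some $\mu\neq1$. Choose such a $\mu$ of maximal degree, and of minimal weight among those of that degree. Every $\nu$ that contributes to (\ref{splitting: commutation}) has degree at most $\deg\mu$. If $\deg\nu<\deg\mu$, then $\mu$ does not occur in $g(\nu)$. If $\deg\nu=\deg\mu$, then the weight of $\nu$ is at least that of $\mu$, and $\mu$ does not occur in $g(\nu)$ by Lemma \ref{prelim: first order}(3). So $d_{\mu}$ vanishes on $\varphi(\gr V^s)=V^s$. This subspace is dense and $d_{\mu}$ is continuous, so $d_{\mu}=0$, a contradiction.

Thus only $\mu=1$ occurs. Now (\ref{splitting: commutation}) shows that $d$ preserves $V$ and is a $k[v]$-linear morphism of FL-modules. It is therefore strict, and $E_{r+1}(K)=R(H^*(V)\otimes k[y])$. The module $H^*(V)$ is finitely presented because the ring $k[v]$ is coherent.
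\end{proof}

\begin{proof}[Proof of Theorem \ref{splitting: main}]
We first reduce to $A=W$. The endomorphism of $\Lambda[[t]]$ that sends all $z_i$ to zero commutes with $\Phi$. Let $K'$ be the pullback of $K$ along it. By (\ref{splitting: linearization}), $\cH=\Hom(K',K)$ is a $\varphi$-complex. Proposition \ref{splitting: pages} shows, by induction on $r$, that $E_r(\cH)\to E_r(\cH/(z))$ is the quotient by the variables $z_i$. In particular it is an isomorphism for $s=0$.

The identity is a cycle in $\cH/(z)$, so its class survives to every page $E_r(\cH)$. Let $h\in\cH^0$ be a lift of weight $0$, and let $\partial$ be the differential of $\cH$. Survival means that $\partial h\in\partial(\fm\cH^0)+\fm^s\cH^1$ for all $s$. In weight $0$ the terms of $\cH$ are products of finite $A$-modules, so they are linearly compact, and $\partial(\fm\cH^0)$ is closed. We can therefore correct $h$ by an element of $\fm\cH^0$ to a cycle, which is an isomorphism $K'\simeq K$. So we may replace $K$ by $K/(z)$.

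Now let $A=W$, and put $K_W=K\otimes_{\Lambda[[t]]}W[t]$. Consider two ring homomorphisms $\psi_0,\psi_1:\Lambda[[t]]\to W$. The first kills $\MU_{>0}$ and $t$. The second is $\Phi$ followed by the map that kills $\MU_{>0}$ and sends $t$ to $1$. Put $C_i=K\otimes_{\Lambda[[t]],\psi_i}W$. Then
\[
C_0=K_W/t,\qquad C_1\simeq K_W/(t-1),
\]
the second by (\ref{splitting: linearization}). By Lemma \ref{prelim: split criterion} it suffices to show that $C_0$ and $C_1$ have isomorphic cohomology.

Both $\psi_i$ send $\fm^s[[t]]$ into $p^sW$, and $t$ into $pW$. They induce maps $k[v]\otimes k[y]\to\gr_pW=k[v_0]$ that fix $v_0$. Filtering $C_i$ by powers of $p$, we obtain maps
\begin{equation}\label{splitting: specialization}
(E_r(K)/t)\otimes_{k[v]\otimes k[y],\psi_i}k[v_0^{\pm1}]\to E_r(C_i)[1/v_0]
\end{equation}
compatible with the differentials. They are isomorphisms for $r=1$.

By Proposition \ref{splitting: pages} and Lemma \ref{prelim: projective}, the complex
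\[
(E_r(K)/t)[1/v_0]=(\gr V_r)[1/v_0]\otimes k[y]
\]
is a bounded complex of finite projective modules. Its cohomology $(E_{r+1}(K)/t)[1/v_0]$ is projective too, so it commutes with every base change. By induction, (\ref{splitting: specialization}) is an isomorphism for all $r$. A finite projective module over a domain has constant rank. So $E_r(C_0)[1/v_0]$ and $E_r(C_1)[1/v_0]$ have equal ranks, for every $r$ and in every cohomological degree.

A perfect complex over $W$ is a sum of shifts of $W$ and of complexes $W\xrightarrow{p^j}W$. A summand of the first kind contributes to $E_r[1/v_0]$ for all $r$, and one of the second kind exactly for $r\leq j$. So these ranks determine the complex, and $C_0\simeq C_1$.
\end{proof}

\section{Degeneration over an arbitrary base}\label{base}

\begin{proof}[Proof of Theorem \ref{intro: splitting}]
Proposition \ref{complex: construction} and Theorem \ref{splitting: main} give the assertion for $\RGamma(Y,\Omega^{\bullet}_{Y/A}(\log E)(-E))$. We may assume that $Y$ has pure relative dimension $d$. The differential $H^d(Y,\Omega^{d-1}_{Y/A})\to H^d(Y,\Omega^d_{Y/A})$ is zero, because it is zero over the fraction field of $A$ and its target is torsion-free. So the trace map extends to de Rham cohomology. By Serre duality, the wedge product then identifies $\RGamma(Y,\Omega^{\bullet}_{Y/A}(\log E))$ with the filtered dual of the previous complex, up to shifts of degree and weight.
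\end{proof}

\begin{cor}\label{base: local}
Let $(X,D)$ be a projective snc pair over $A$ whose closed fiber satisfies (\ref{intro: vanishing}), and let $(Y,E)$ be obtained from it as in Theorem \ref{intro: main}. Then the Hodge filtration on $\RGamma(Y,\Omega^{\bullet}_{Y/A}(\log E))$ is split.
\end{cor}

\begin{proof}
By Theorem \ref{intro: lift} the scheme $X$ has an $\MU$-lift in a toric scheme whose toric divisors cut out the $D_i$. By the discussion after Definition \ref{lift: def}, so does $Y$. Now apply Theorem \ref{intro: splitting}.
\end{proof}

Corollary \ref{intro: crystalline} follows from the case $A=W$ and Lemma \ref{prelim: vanishing}, because $X$ is projective by ampleness of $\omega_{X/W}^{-1}$, and $H^n_{\mathrm{cris}}(Y_k/W)=H^n_{\dR}(Y/W)$.

\begin{proof}[Proof of Theorem \ref{intro: main}]
It suffices to find, for each $s\in S$, a faithfully flat $\cO_{S,s}$-algebra over which the filtered complex $Rf_*\Omega^{\bullet}_{Y/S}(\log E)$ is split. Indeed, this complex commutes with derived base change, being split is preserved by base change, and the vanishing of differentials can be tested after a faithfully flat extension.

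If $s$ has characteristic zero, then over $\cO_{S,s}$ the Hodge cohomology modules are free and the spectral sequence degenerates, by Deligne's theorem \cite{Del}; see \cite[\S1.4]{Katz} for the logarithmic case. So the complex is split.

Suppose that $s$ has characteristic $p$. Choose a flat local map from $\cO_{S,s}$ to a complete noetherian local ring $O$ with algebraically closed residue field $k$. By Lemma \ref{prelim: vanishing} the pair $(X_k,D_k)$ satisfies (\ref{intro: vanishing}). In particular,
\[
H^2(X_k,T_{X_k}(-\log D_k))=0\qquad\text{and}\qquad H^2(X_k,\cO_{X_k})=0.
\]
By the first equality, the pair has a versal formal deformation over a ring $A=W[[z_1,\ldots,z_l]]$. By the second, an ample line bundle extends to it, so it algebraizes to a projective snc pair over $A$. By versality and Grothendieck's existence theorem, $(X_O,D_O)$ is the base change of this pair along a map $A\to O$. Corollary \ref{base: local} now shows that the filtered complex is split over $O$.
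\end{proof}

\begin{thebibliography}{HRW}

\bibitem[Ang]{Ang} V. Angeltveit, {\it Topological Hochschild homology and cohomology of $A_\infty$ ring spectra}, Geom. Topol. 12 (2008).

\bibitem[Ant]{Ant} B. Antieau, {\it Periodic cyclic homology and derived de Rham cohomology}, Ann. K-Theory 4 (2019).

\bibitem[BO]{BO} P. Berthelot, A. Ogus, {\it Notes on crystalline cohomology}, Princeton University Press, 1978.

\bibitem[BMS]{BMS} B. Bhatt, M. Morrow, P. Scholze, {\it Topological Hochschild homology and integral $p$-adic Hodge theory}, Publ. Math. IH\'ES 129 (2019).

\bibitem[CL]{CL} S. Carmeli, K. Luecke, {\it Tate-valued characteristic classes II: applications}, preprint, 2025.

\bibitem[Del]{Del} P. Deligne, {\it Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales}, Publ. Math. IH\'ES 35 (1968).

\bibitem[DI]{DI} P. Deligne, L. Illusie, {\it Rel\`evements modulo $p^2$ et d\'ecomposition du complexe de de Rham}, Invent. Math. 89 (1987).

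\bibitem[Dev]{Dev} S. Devalapurkar, {\it Lifting to truncated Brown-Peterson spectra and Hodge-de Rham degeneration in characteristic $p>0$}, 2025.

\bibitem[FL]{FL} J.-M. Fontaine, G. Laffaille, {\it Construction de repr\'esentations $p$-adiques}, Ann. Sci. \'Ec. Norm. Sup\'er. 15 (1982).

\bibitem[FM]{FM} J.-M. Fontaine, W. Messing, {\it $p$-adic periods and $p$-adic \'etale cohomology}, Contemp. Math. 67 (1987).

\bibitem[Fuj]{Fuj} T. Fujita, {\it Vanishing theorems for semipositive line bundles}, Lecture Notes in Math. 1016 (1983).

\bibitem[HRW]{HRW} J. Hahn, A. Raksit, D. Wilson, {\it A motivic filtration on the topological cyclic homology of commutative ring spectra}, arXiv:2206.11208.

\bibitem[Har]{Hara} N. Hara, {\it A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. 120 (1998).

\bibitem[IY]{IY} R. Ishizuka, S. Yoshikawa, {\it Hodge-Tate splitting and Akizuki-Nakano vanishing in positive characteristic}, arXiv:2609.00567.

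\bibitem[Kal]{Kal} D. Kaledin, {\it Non-commutative Hodge-to-de Rham degeneration via the method of Deligne-Illusie}, Pure Appl. Math. Q. 4 (2008).

\bibitem[Kat]{Katz} N. Katz, {\it Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972).

\bibitem[KN]{KN} A. Krause, T. Nikolaus, {\it B\"okstedt periodicity and quotients of DVRs}, Compos. Math. 158 (2022).

\bibitem[LW]{LW} R. Liu, G. Wang, {\it Topological cyclic homology of local fields}, Invent. Math. 230 (2022).

\bibitem[HA]{HA} J. Lurie, {\it Higher algebra}, 2017.

\bibitem[SAG]{SAG} J. Lurie, {\it Spectral algebraic geometry}, 2018.

\bibitem[Mat]{Mat} A. Mathew, {\it Kaledin's degeneration theorem and topological Hochschild homology}, Geom. Topol. 24 (2020).

\bibitem[NS]{NS} T. Nikolaus, P. Scholze, {\it On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[Ogu]{Ogus} A. Ogus, {\it $F$-crystals, Griffiths transversality, and the Hodge decomposition}, Ast\'erisque 221 (1994).

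\bibitem[Pet1]{Pet1} A. Petrov, {\it Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv:2302.11389.

\bibitem[Pet2]{Pet2} A. Petrov, {\it Decomposition of de Rham complex for quasi-$F$-split varieties}, arXiv:2502.13356.

\bibitem[Tak]{Tak} T. Takamatsu, {\it On the Witt liftability of quasi-$F$-split Calabi-Yau varieties}, arXiv:2610.38427.

\bibitem[Wag]{Wag} F. Wagner, {\it $q$-de Rham cohomology and topological Hochschild homology over $ku$}, preprint, 2025.

\end{thebibliography}

\end{document}
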